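# Primes in arithmetic progressions with factorable weights: the exponent 5/8 for large residues, and well-factorable weights beyond 4/7

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Call $\lambda$ *$k$-fold well factorable of level $Q$* if, whenever $Q=Q_1\cdots Q_k$ with all $Q_i\ge1$, we can write $\lambda=\gamma_1*\cdots*\gamma_k$ with $|\gamma_i|\le1$ and $\gamma_i$ supported on $[1,Q_i]$. The cases $k=2$ and $k=3$ are the *well-factorable* weights of Iwaniec [I] and the *triply well-factorable* weights of Maynard [M]. We study the estimate
$$\sum_{(q,a)=1}\lambda_q\Big(\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Big)\ll\frac{x}{(\log x)^B}\qquad\text{for every }B>0\tag{1}$$
for weights of level $x^{\vartheta-\varepsilon}$. The best previous exponents $\vartheta$ known to me are the following.

* **Triply well-factorable weights, fixed $a$.** Maynard [M, Theorem 1.1] obtained $3/5$, Lichtman [L2] obtained $66/107$, and Pascadi [P2, Theorem 1.3] obtained $5/8$.
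* **Triply well-factorable weights, $|a|$ as large as $x$.** This is the range relevant to Goldbach's problem. Lichtman [L2, Theorem 1.7] obtained $153/256=0.597\ldots$, and $5/8$ under the Ramanujan–Petersson conjecture. Pascadi [P2, §1] suggested that $5/8$ should be attainable in this range when $a$ itself factors well.
* **Arbitrary well-factorable weights, fixed $a$.** Bombieri, Friedlander and Iwaniec [BFI, Theorem 10] obtained $4/7=0.571\ldots$ in 1986. The larger exponents $7/12$, $10/17$ and $3/5$ of [M], [L1] and [P2] concern particular linear sieve weights.

We improve the last two records unconditionally.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\lambda$ is triply well factorable of level $Q\le x^{5/8-\varepsilon}$, then (1) holds uniformly for all integers $0<|a|\le x^{1+\delta}$. The implied constant depends only on $\varepsilon$ and $B$.*

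**Theorem 2.** *Let $a\ne0$ and $\varepsilon>0$. If $\lambda$ is well factorable of level $Q\le x^{37/64-\varepsilon}$, then (1) holds, with a constant depending only on $a,\varepsilon,B$. Here $37/64=0.578125$.*

Theorem 1 contains all the results for triply well-factorable weights listed above. For fixed $a$ it does not raise Pascadi's exponent $5/8$. Its gain is the range of $a$, in which the exponent rises from $153/256$ to $5/8$.

We follow the dispersion method of [BFI, M], with its two applications of Cauchy–Schwarz, and we separate characters of small conductor as in Drappeau [D]. There are three new ingredients.

1. We treat the variance produced by the second Cauchy–Schwarz as a determinant equation, a viewpoint developed in [GM]. We apply Poisson summation so that the determinant stands alone in one argument of a Kloosterman sum. A known bound for a single Fourier coefficient then replaces both the Selberg and the Ramanujan–Petersson conjectures.
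2. We prove a second bilinear estimate, which retains a congruence that is discarded in [M].
3. We use unique factorization of Dirichlet polynomials to show that every factorable weight has the combinatorial structure of a sieve weight.

## 2. Notation and the spectral input

We write $\mathbf e(t)=\exp(2\pi it)$, and $n\sim N$ means $N<n\le2N$. All size parameters lie between $x^{-O(1)}$ and $x^{O(1)}$. A small constant $\eta>0$ is chosen last, and $Z=x^\eta$.

The notation $U\lesssim V$ means $U\ll x^\xi V$ for some $\xi=\xi(\eta)>0$ that tends to $0$ with $\eta$. A smooth function is *flat* if it is supported on $|v|\lesssim1$ and its derivatives of order $j\ge0$ are $O_j(x^{(j+1)\xi})$. Its Fourier transform is then $\lesssim1$, and is negligible outside a range $\lesssim1$. We omit negligible terms. We freely use the divisor bound and $\sum_{0<n\le N}(n,k)\le N\tau(k)$.

For a periodic function $h$ on an arithmetic progression $\mathcal P$ of difference $k$, with mean value $\mathbb Eh$, put
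$$\operatorname{Err}_\Psi[h]=\sum_{y\in\mathcal P}\Psi(y)h(y)-\frac{\mathbb Eh}{k}\int\Psi .$$
This is bilinear, invariant under affine changes of variable, and additive when $\mathcal P$ is split into subprogressions.

**Lemma 3.** *Let $(r,s)=1$, $q=rs$, $A\ne0$, $(A,q)=1$, $H\ge1/2$ and $|A|H\lesssim\mathcal Y^2$. Let $\Phi$ be flat and supported on $v\asymp1$. Then for all complex $b_h$,*
$$\sum_{h\sim H}b_h\sum_{\substack{s\mid c\\(c,r)=1}}\Phi\Big(\frac{c\sqrt r}{\mathcal Y}\Big)S(A\bar r,\pm h;c)\lesssim\mathcal Y\|b\|_2\Big(1+\frac Hq\Big)^{1/2}\Big(1+\frac{\mathcal Y}{q\sqrt H}\Big)^{1/2}.$$

*Proof.* The case $\mathcal Y\ll1$ is trivial. Otherwise we use [P1, Corollary 5.5], which is written in classical notation in [DRZ, Lemma 2.5] and rests on [DI] and [T]. Together with Selberg's bound $\lambda_1\ge3/16$, it gives, for $\Phi$ with bounded derivatives, the bound
$$x^{o(1)}(1+T_0)^{1/2}\mathcal Y\|b\|_2\Big(1+\frac{|A|H}{\mathcal Y^2}+\frac{\sqrt{|A|}}q\Big)^{1/2}\Big(1+\frac{|A|H}{\mathcal Y^2}+\frac Hq\Big)^{1/2},$$
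where $T_0\le\mathcal Y/(\max(\sqrt{|A|},q)\sqrt H)$. The sum is linear in $\Phi$, so the constant involves only finitely many derivatives, and a flat $\Phi$ costs a factor $\lesssim1$. Finally,
$$(1+T_0)\Big(1+\frac{\sqrt{|A|}}q\Big)\ll1+\frac{\sqrt{|A|}}q+\frac{\mathcal Y}{q\sqrt H}\lesssim1+\frac{\mathcal Y}{q\sqrt H}.\qquad\square$$

## 3. A determinant equation

Let $A\ne0$, let $e_1,\dots,e_4$ be positive integers coprime to $A$, and put $E=e_1e_2e_3e_4$. Let $C,J\lesssim Y$, put $X=CJ$, and suppose $|A|\lesssim X$.

Let $\mathcal F,\mathcal T$ be finite sets and $P=|\mathcal F||\mathcal T|$. Attach an integer $f^*$ to each $f\in\mathcal F$ and an integer $t^*$ to each $t\in\mathcal T$. Suppose the pair $(f^*\bmod e_2e_4,\ t^*\bmod e_3e_4)$ takes each value at most $\kappa$ times.

Let $G_t(v_1,v_2,v_3)$ be uniformly flat functions supported on $v_1\asymp1$, satisfying
$$\sum_{t\in\mathcal T}\iint G_t(v_1,v_2,v_3)\,dv_2\,dv_3\lesssim1.\tag{2}$$
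Let $\mathcal N$ be the sum of $G_t(y/Y,j/J,c/C)$ over $f\in\mathcal F$, $t\in\mathcal T$ and integers $y,j,c,d$ with $dy-cj=A$ and
$$e_1\mid y,\qquad e_2\mid j+f^*y,\qquad e_3\mid c+t^*y,\qquad e_4\mid d+f^*c+t^*j+f^*t^*y.\tag{3}$$

**Lemma 4.** *With $\Pi^2=P^2+P\kappa\,e_4Y^2/(e_1X)$, we have*
$$\mathcal N\lesssim\frac{|\mathcal F|X}E+\frac{PX}E\Big(\frac{e_2}J+\frac{e_3}C\Big)+\Pi\Big(X^{1/2}+\frac{X^{3/4}}{E^{1/2}}\Big).$$

*Proof.* Put $r=e_2e_3$, $s=e_1e_4$ and $z=e_4y$. Write the last three linear forms in (3) as $e_2k_2$, $e_3k_3$, $e_4k_4$. The equation becomes $zk_4-rk_2k_3=A$. Thus the conditions are
$$z\asymp z_1:=e_4Y,\qquad s\mid z,\qquad(z,r)=1,\qquad k_2k_3\equiv-A\bar r\pmod z.$$
We may assume $(r,s)=1$. Poisson summation in $k_2,k_3$ gives
$$\mathcal N=\sum_{f,t}\sum_z\frac X{rz^2}\sum_{n,m\in\mathbb Z}\widehat G_t\Big(\frac z{z_1};\frac{nJ}{e_2z},\frac{mC}{e_3z}\Big)\mathbf e\Big(-\frac{nf^*}{e_2e_4}-\frac{mt^*}{e_3e_4}\Big)\mathcal K(n,m;z),$$
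where the Fourier transform is in the last two variables, and
$$\mathcal K(n,m;z)=\sum_{k_2k_3\equiv-A\bar r\ (z)}\mathbf e\Big(\frac{nk_2+mk_3}z\Big)=\sum_{\delta\mid(m,n,z)}\delta\,S\Big(-A\bar r,\frac{mn}{\delta^2};\frac z\delta\Big).$$
The last equality is a form of the Selberg–Kuznetsov identity. To check it, detect the congruence by additive characters $h\bmod z$, put $\delta=(h,z)$, and sum over $k_3$ and then $k_2$.

Only $|n|\lesssim N_0:=e_2z_1/J$ and $|m|\lesssim M_0:=e_3z_1/C$ contribute. Note that
$$N_0\gtrsim e_2e_4,\qquad M_0\gtrsim e_3e_4,\qquad M_0N_0=rz_1^2/X.\tag{4}$$

*Terms with $mn=0$.* We have $\mathcal K(0,0;z)\le z\tau(z)$. By (2), the terms $m=n=0$ contribute $\lesssim|\mathcal F|X/E$.

If $m=0\ne n$ and $z=sk$, the bound for Ramanujan sums gives $\mathcal K\lesssim(nA,z)\le(n,s)(nA,k)$. These terms contribute
$$\lesssim P\,\frac X{rz_1^2}\,N_0\,\frac{z_1}s=\frac{PX}E\,\frac{e_2}J.$$
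The terms $n=0\ne m$ are symmetric.

*Terms with $mn\ne0$.* Fix $\delta$, which is coprime to $r$, and fix the sign of $mn$. Restrict to $h=|mn|/\delta^2\sim H$. The modulus $z/\delta$ runs over the multiples of $s/(s,\delta)$ that are coprime to $r$.

Up to a negligible tail, $(z_1/z)^2\widehat G_t$ is a flat function of $(z/z_1,n/N_0,m/M_0)$. Fourier inversion separates these three variables at a cost $\lesssim1$, leaving bounded coefficients $u_t$. We obtain $X/(\delta\mathcal Y^2)$ times a sum as in Lemma 3, with
$$q=\frac E{(s,\delta)},\qquad\mathcal Y=\frac{z_1\sqrt r}\delta,\qquad H\lesssim\frac{\mathcal Y^2}X,$$
$$|b_h|\le\sum_{|mn|=\delta^2h}\Big|\sum_f\mathbf e\Big(-\frac{nf^*}{e_2e_4}\Big)\Big|\,\Big|\sum_tu_t\,\mathbf e\Big(-\frac{mt^*}{e_3e_4}\Big)\Big|,$$
where $m,n$ lie in the ranges above. In particular $|A|H\lesssim\mathcal Y^2$.

Trivially $\|b\|_2^2\lesssim HP^2$. By the divisor bound, (4), and orthogonality over complete periods in $n$ and $m$, we also have $\|b\|_2^2\lesssim M_0N_0P\kappa$. Hence
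$$\|b\|_2^2\,(1+H/q)\lesssim H\big(P^2+P\kappa M_0N_0/q\big)\le H(s,\delta)\Pi^2.$$
Lemma 3 bounds the contribution by
$$\frac{(s,\delta)}\delta\,\Pi\,\frac{X\sqrt H}{\mathcal Y}\Big(1+\frac{\mathcal Y}{E\sqrt H}\Big)^{1/2}\lesssim\frac{(s,\delta)}\delta\,\Pi\,X^{1/2}\Big(1+\frac{X^{1/2}}E\Big)^{1/2},$$
since the left side increases with $H$. Summing over $\delta$ and dyadic $H$ finishes the proof. $\square$

## 4. A variance estimate

Fix $A\ne0$ and a squarefree $\sigma$. Let $v_\ell$ and $v'_\ell$ be $O(x^{o(1)})$ and supported on $\ell\asymp L_1$ and $\ell\asymp L_2$ respectively. Assume that $\ell$ is squarefree and coprime to $A$ when $v_\ell\ne0$. Assume the same of $\sigma\ell$ when $v'_\ell\ne0$. Put
$$\omega_1(y)=\sum_{\ell\mid y}v_\ell,\qquad\omega_2(y)=\sum_{\sigma\ell\mid y}v'_\ell.$$

For $c,d\ge1$, the integer solutions $(y,j)$ of $dy-cj=A$ form finitely many *orbits* $\mathcal O$ under translation by $\sigma(c,d)$. On each orbit, $y$ runs over a progression of difference $\sigma c$. Let $W$ be flat and supported on $v\asymp1$ or on $-v\asymp1$. On this progression define
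$$\mathcal D_f(\mathcal O)=\operatorname{Err}_{W(y/Y)}\big[\omega_1(y)\,\omega_2(y+fj)\big].$$

**Proposition 5.** *Let $F\ge1$ and put $X=YD$, $J=X/C$, $T=Y/(\sigma C)$ and $\mathcal L=\sigma L_1^2L_2^2$. Suppose that*
$$|A|\lesssim X,\qquad T\ge1,\qquad1\lesssim\frac CD\lesssim\frac{FL_1}{\sigma L_2},\qquad F\lesssim\sigma L_2^2.$$
*Then*
$$\sum_{|f|\le F}\ \sum_{c\asymp C}\sum_{d\asymp D}\sum_{\mathcal O}|\mathcal D_f(\mathcal O)|^2\lesssim\frac{FTX}\sigma\,\Xi,\qquad\Xi=\frac1T+\frac{\sigma L_2^2}J+\frac{L_1L_2}C+\frac{\mathcal L}{X^{1/2}}+\frac{\mathcal L^{1/2}}{X^{1/4}}.$$

*Proof.* After changing the signs of $y,j,A$ if necessary, $W$ is supported on $v\asymp1$.

*Reduction to a weight of integral zero.* Put $W_0(v)=W(v)-\frac12W(v/2)$. Then $\int W_0=0$ and
$$W(v)=\sum_{0\le i<I}2^{-i}W_0(v/2^i)+2^{-I}W(v/2^I).$$
Along an orbit, $\omega_1\omega_2$ is a sum of functions whose periods are $O(L_1L_2)$ steps. By Poisson summation, the last term contributes negligibly once $2^IT$ exceeds $L_1L_2$ by a suitable factor $\lesssim1$. Take the least such $I\ge0$.

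Replacing $Y$ by $2^iY$ preserves the hypotheses, multiplies $TX$ by $4^i$, and does not increase $\Xi$. By Minkowski's inequality we may therefore assume that
$$\int W=0,\qquad T\lesssim L_1L_2.$$

*Opening the square.* Insert smooth majorants $\psi(c/C)\psi(d/D)$. Two points of one orbit differ by $\sigma t(c,d)$ with $|t|\ll T$. We obtain a sum over $\ell_1,\ell_3\asymp L_1$, over $\ell_2,\ell_4\asymp L_2$, over $f,t$, and over solutions of $dy-cj=A$ with
$$\ell_1\mid y,\quad\sigma\ell_2\mid y+fj,\quad\ell_3\mid y+\sigma tc,\quad\sigma\ell_4\mid y+fj+\sigma t(c+fd).\tag{5}$$
The weight is $G_t(y/Y,j/J,c/C)$, where
$$G_t(v_1,v_2,v_3)=\psi(v_3)\,\psi\Big(\frac{A/X+v_2v_3}{v_1}\Big)W(v_1)\,\overline{W(v_1+tv_3/T)}.$$
These functions are uniformly flat.

Fix the $\ell_i$ and define the squarefree numbers
$$\rho=[\ell_3,\sigma\ell_4]/\sigma,\qquad\rho'=\sigma[\ell_2,\ell_4],\qquad\ell^*=[\ell_1,\sigma\ell_2,\ell_3,\sigma\ell_4].$$
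Fix also $g=(t,\rho)$ and $g'=(f,\rho')$. There are $x^{o(1)}$ choices, and each defines sets $\mathcal T$ and $\mathcal F$. Since $\int W=0$, the sum of $W$ over any arithmetic progression is $O(\|W'\|_1)$. So (2) follows by Möbius inversion.

Choose $t^*,f^*$ with $t^*\sigma t\equiv1\pmod{\rho/g}$ and $f^*f\equiv1\pmod{\rho'/g'}$. The four forms in (5) are
$$(1,u)\begin{pmatrix}y&j\\c&d\end{pmatrix}\binom1{u'},\qquad u\in\{0,\sigma t\},\quad u'\in\{0,f\}.$$
Modulo a prime $p\mid\sigma\ell_3\ell_4$, the vector $(1,\sigma t)$ is a unit multiple of $(t^*,1)$ if $p\mid\rho/g$, and equals $(1,0)$ otherwise. Modulo a prime $p\mid\rho'$, the vector $(1,f)$ is a unit multiple of $(f^*,1)$ if $p\mid\rho'/g'$, and equals $(1,0)$ otherwise.

Hence (5) is equivalent to (3), for squarefree $e_i$ depending only on $\sigma$, the $\ell_i$, $g$ and $g'$. They satisfy
$$\ell_1\mid e_1,\quad e_4\mid\ell_4,\quad[e_3,e_4]=\rho/g,\quad[e_2,e_4]=\rho'/g',\quad[e_1,e_2,e_3,e_4]=\ell^*.$$
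In particular $E\ge\ell^*$, $e_2\ll\sigma L_2^2$ and $e_3\ll L_1L_2$.

The class of $t^*$ modulo $e_3e_4$ determines $t$ modulo $\rho$. Likewise the class of $f^*$ modulo $e_2e_4$ determines $f$ modulo $\rho'$. Therefore
$$\kappa\ll(1+T/\rho)(1+F/\rho')\lesssim(\ell_3,\sigma\ell_4)(\ell_2,\ell_4)\ll\mathcal L/\ell^*.$$
Also $P\ll FT$ and
$$\frac{e_4Y^2}{e_1X}\ll\frac{L_2}{L_1}\cdot\frac{\sigma TC}D\lesssim FT.$$
Thus $\Pi\lesssim FT(\mathcal L/\ell^*)^{1/2}$. Since $\ell^*\ll\mathcal L$, Lemma 4 gives $\mathcal N\lesssim FTX\,\Xi/\ell^*$.

Finally, $\ell^*$ is a multiple of $\sigma$, and each value arises from at most $\tau(\ell^*)^4$ quadruples. Hence $\sum_{\ell_1,\dots,\ell_4}1/\ell^*\lesssim1/\sigma$. $\square$

## 5. Bilinear forms

For $(a,q)=1$ define
$$\mathfrak u(n;q)=1_{n\equiv a\ (q)}-\frac{1_{(n,q)=1}}{\varphi(q)}\sum_{\substack{w\mid q\\w\le Z}}\ \sum_{\chi\bmod w}^{*}\chi(n\bar a),$$
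where $*$ restricts to primitive characters. The inner sum has absolute value at most $(w,n-a)$, so
$$\sum_{n\bmod q}|\mathfrak u(n;q)|\ll x^{o(1)}.\tag{6}$$

**Proposition 6.** *Let $\varepsilon>0$, and let $\eta$ be sufficiently small in terms of $\varepsilon$. Let $MN\asymp x$, $x^\varepsilon\le N\le M$ and $0<|a|\le xZ$. Let $\alpha_m,\beta_n,\gamma_i(q_i)$ be $1$-bounded and supported on $m\sim M$, $n\sim N$, $q_i\sim Q_i$, with $(q_i,a)=1$. Suppose one of the following holds:*

* **(0)** $Q_1Q_2Q_3\le x^{1/2}/Z$;
* **(I)** $Q_1\le Nx^{-\varepsilon}$, $\ N^2Q_2Q_3^2\le x^{1-\varepsilon}$, $\ (N/Q_1)^3Q_2^4\le x^{1-\varepsilon}$;
* **(II)** $Q_1\le Nx^{-\varepsilon}$, $\ NQ_1Q_3\le x^{1-\varepsilon}$, $\ Q_2^8Q_3^6\le x^{1-\varepsilon}$.

*Then*
$$\mathcal S:=\sum_{q_1,q_2,q_3}\gamma_1(q_1)\gamma_2(q_2)\gamma_3(q_3)\sum_{m,n}\alpha_m\beta_n\,\mathfrak u(mn;q_1q_2q_3)\ll xZ^{-1/9}.$$

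*Proof.* Write $R=Q_2Q_3$, $Q=Q_1R$ and $F=N/Q_1$. The function $\mathfrak u$ involves only characters of conductor greater than $Z$. So the multiplicative large sieve gives
$$\mathcal S\ll x^{o(1)}\big(Qx^{1/2}+xN^{-1/2}+x/Z\big).$$
This settles (0), and we assume from now on that $Q>x^{1/2}/Z$. In case (I) we have $NR\le x^{5/8}$, and in case (II) we have $NR\ll x^{2/3-\varepsilon/6}$.

### Step 1. Reductions

By (6), the terms with $n\mid a$ contribute $\ll x^{o(1)}(M+Q)$. Delete them, so that $mn\ne a$ for every integer $m$.

Let $s$ be the squarefull part of $q_2$ in case (I), and of $q_2q_3$ in case (II). By (6), the terms with $s>Z^{1/4}$ contribute $\ll x^{1+o(1)}Z^{-1/8}$. In the other terms, fix the factors of $q_2,q_3$ that make up $s$ and move them into $q_1$. There are $\ll x^{o(1)}Z^{1/4}$ choices, and the hypotheses persist with $\varepsilon/2$ in place of $\varepsilon$.

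It therefore suffices to prove $\mathcal S\ll x^{1+o(1)}Z^{-1/2}$ when $q_2$, respectively $q_2q_3$, is restricted to be squarefree. Let $\gamma_r$ be the resulting coefficient of $r=q_2q_3$, and put
$$G(m)=\sum_{r,n}\gamma_r\beta_n\,\mathfrak u(mn;q_1r)=G'(m)-G''(m).$$
Here $G'$ comes from the congruence and $G''$ from the characters.

Let $\Psi(m)=\psi(m/M)$ be a smooth majorant of $m\sim M$. Below, $q_1\sim Q_1$ and $(q_1,a)=1$. By Cauchy–Schwarz it suffices to show that
$$\sum_{q_1}\sum_m\Psi(m)|G(m)|^2=\Big(\int\Psi\Big)\sum_{q_1}\mathbb E|G|^2+\sum_{q_1}\operatorname{Err}_\Psi\big[|G|^2\big]\ll\frac{x^{1+o(1)}F}Z.\tag{7}$$
Any term that is $\lesssim x^{1-\varepsilon'}F$, with $\varepsilon'>0$ depending only on $\varepsilon$, is acceptable.

### Step 2. The mean value

Distinct primitive characters give orthogonal functions of $m$. By Möbius inversion,
$$\Big|\sum_{(n,q_1r)=1}\beta_n\chi(n)\Big|^2\ll x^{o(1)}\mathcal B(\chi),\qquad\mathcal B(\chi)=\sum_{e\ge1}\Big|\sum_n\beta_{en}\chi(n)\Big|^2.$$
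There are $\ll R(w,q_1)/w$ values of $r$ with $w\mid q_1r$. Hence
$$\mathbb E|G|^2\ll x^{o(1)}\sum_{Z<w\ll Q}\frac{(w,q_1)^2}{w^2Q_1^2}\sum_{\chi\bmod w}^{*}\mathcal B(\chi).$$
Now use $\sum_{q_1}(w,q_1)^2\ll Q_1\tau(w)\min(w,Q_1)$, and apply the large sieve on dyadic ranges $w\sim V$. The first term in (7) is
$$\ll\frac{x^{o(1)}M}{Q_1}\max_{V\ge Z}\frac{\min(V,Q_1)}{V^2}(V^2+N)N\ll x^{1+o(1)}\Big(1+\frac FZ\Big).$$
This is acceptable since $F\ge Z$.

### Step 3. The errors involving $G''$

For characters of modulus at most $Z$, Möbius inversion gives $\operatorname{Err}_\Psi[\chi\overline{\chi'}(m)1_{(m,k)=1}]\lesssim1$. Thus
$$\sum_{q_1}\operatorname{Err}_\Psi\big[|G''|^2\big]\lesssim Q_1F^2=NF,$$
which is acceptable.

For the cross term, expand $G'$ with variables $r,n$ and $G''$ with variables $r',n'$ and $\chi\bmod w$. We claim that
$$\sum_{\substack{(q_1,n')=1\\w\mid q_1r'}}\frac{\operatorname{Err}_\Psi\big[\bar\chi(m)1_{(m,r')=1}1_{q_1r\mid mn-a}\big]}{\varphi(q_1r')}\lesssim\frac{(a,n)(NR)^{1/2}}Q.\tag{8}$$
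Summing (8) over $r,n,r',n',\chi$ gives $\lesssim F(NR)^{3/2}$, which is acceptable.

To prove (8), detect $(m,r')=1$ by Möbius inversion, so that $e\mid m$ for some $e\mid r'$. Fix $m_0=m/e$ modulo $w$. We may assume $(q_1r,en)=1$, because $(q_1r,a)=1$. In terms of $k=(mn-a)/(q_1r)$, the conditions on $m$ read
$$q_1rk\equiv b\pmod{enw},\qquad b=enm_0-a.$$
Write $enw=cw'$, where $w'$ is the largest divisor of $w$ coprime to $en$. Fix $q_1$ and $k$ modulo $w'$. What remains is $k\equiv b\,\overline{q_1r}\pmod c$. Note that $Q_1\le c\lesssim NR$ and $(b,c)\le w(a,n)$.

Apply Poisson summation in $k$, whose range has length $\asymp x/Q$. The error becomes $x/(Qc)$ times a weighted sum of $\mathbf e(hb\,\overline{q_1rw'}/c)$ over $0<|h|\lesssim Qc/x$. Since $|a|\lesssim x$, the weights have size and total variation $\lesssim1$ in $q_1$.

Expand the condition $(q_1,an')=1$ by Möbius inversion, and use
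$$\frac1{\varphi(q_1r')}=\frac1{q_1\varphi(r')}\sum_{g\mid q_1,\ (g,r')=1}\frac{\mu^2(g)}{\varphi(g)}.$$
At a cost $x^{o(1)}$, the variable $q_1$ now runs over the integers coprime to $c$ in a progression. Either its difference is coprime to $c$ or the sum is empty. Completion and Weil's bound show that the sum over $q_1$ is $\lesssim c^{1/2}(hb,c)^{1/2}/Q$. Summing over $h$ proves (8).

### Step 4. Preparing the main error

Put $\omega(y)=\sum_{r\mid y}\gamma_r$. In $|G'|^2$, the two copies of $n$ satisfy $n'=n+fq_1$ with $|f|\le F$. So we must bound
$$\mathcal E=\sum_{q_1,n,f}\beta_n\overline{\beta_{n'}}\operatorname{Err}_\Psi\Big[1_{q_1\mid mn-a}\ \omega\Big(\frac{mn-a}{q_1}\Big)\overline{\omega\Big(\frac{mn'-a}{q_1}\Big)}\Big].$$

Each $f$ contributes $\ll x^{1+o(1)}$. For the sum over $m$, this follows from the divisor bound, because $mn,mn'\ne a$. For the mean value, it follows from $\sum_{r,r'}1/[r,r']\ll x^{o(1)}$. In the same way, the part of the weight with $|mn-a|\ll x/Z$ contributes $\ll x^{1+o(1)}/Z$ for each $f$.

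We may thus assume $f\ne0$. By a smooth dyadic partition we may also restrict the weight to $\pm(mn-a)\asymp x'$, where $x/Z\ll x'\ll xZ$.

In both cases below we write $mn-a=ky$, where $k\asymp x'/Y$ depends only on the outer variables. The weight is then a uniformly flat function of $y/Y$. By Fourier inversion, at a cost $\lesssim1$, we may replace it by a function $W(y/Y)$ as in §4 that does not depend on the outer variables.

### Step 5. Case (I)

Expand the first $\omega$ with variables $q_2,q_3$, and the second with variable $r'$. Fix $f$ and $e=(q_2,f)$. There are $\lesssim F$ pairs $(f,e)$. For each tuple $(q_1,n,q_3,r')$ put
$$y=\frac{mn-a}{q_1q_3e},\qquad j=\frac{mn'-a}{q_1r'},\qquad c=nr',\qquad d=n'q_3e.$$
Then $dy-cj=-af$. The sum over $q_2$ is $\omega_1(y)$, with $v_\ell=\gamma_2(e\ell)1_{(\ell,f)=1}$.

The $m$ for which $y,j$ are integers form at most one class modulo $q_1[q_3e,r']$. Adding $q_1q_3er'$ to $m$ adds $(c,d)$ to $(y,j)$. So this class consists of $(q_3e,r')$ orbits with $\sigma=1$. It is empty unless $(q_3e,r')\mid f$.

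Since $\sum_{r'}(r',f)\lesssim R$, the number of pairs consisting of a tuple and one of its orbits is $\lesssim U:=NQ_1Q_3R$. Each $(c,d)$ arises from $x^{o(1)}$ tuples, because $q_1=(n'-n)/f$.

Apply Cauchy–Schwarz and Proposition 5, taking $\omega_2=1$ and taking the parameters $\sigma,L_2,F$ of that proposition equal to $1$. Its other parameters are
$$A=-af,\quad L_1=\frac{Q_2}e,\quad C=NR,\quad D=NQ_3e,\quad Y=\frac{x'}{Q_1Q_3e},\quad X=x'F,\quad T=\frac{x'}{eU}.$$
The hypotheses hold, because $C/D=L_1\gg1$ and $eU\le FU=N^2Q_2Q_3^2\le x^{1-\varepsilon/2}$. The pair $(f,e)$ therefore contributes
$$\lesssim(UTX\Xi)^{1/2}=x'(F\Xi/e)^{1/2}.$$
Term by term,
$$\frac{F\Xi}e\lesssim\frac{N^2Q_2Q_3^2}x+\frac{NR}x+\frac{Q_2}Q+\Big(\frac{FQ_2^4}x\Big)^{1/2}+\Big(\frac{F^3Q_2^4}x\Big)^{1/4}.$$
By (I) and $Q\gtrsim x^{1/2}$, each term saves a fixed power of $x$. So $\mathcal E$ is acceptable.

### Step 6. Case (II)

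In the second $\omega$, fix $q_3=\sigma$. Put
$$y=\frac{mn-a}{q_1},\qquad j=m,\qquad c=n,\qquad d=q_1.$$
Then $dy-cj=-a$ and $(mn'-a)/q_1=y+fj$. Apart from a bounded factor, the summand is $\omega_1(y)\omega_2(y+fj)$, where $\omega_1=\omega$ and $v'_\ell=\overline{\gamma_2(\ell)}\mu^2(\sigma\ell)$.

For given $q_1,n,f$, it is supported on $mn'\equiv a\pmod{q_1\sigma}$, which is at most one orbit. Apply Cauchy–Schwarz in $q_1,n,f$, and then Proposition 5 with the present $F$ and
$$A=-a,\quad L_1=R,\quad L_2=Q_2,\quad C=N,\quad D=Q_1,\quad Y=\frac{x'}{Q_1},\quad X=x',\quad T=\frac{x'}{\sigma NQ_1}.$$
We have $T\ge1$, $C/D=F$ and $L_1\asymp\sigma L_2$. The remaining hypothesis follows from
$$F\le\frac x{Q_1^2Q_3}\le Z^2Q_2^2Q_3.$$
Therefore
$$\mathcal E\lesssim\sum_{\sigma\sim Q_3}\Big(FNQ_1\cdot\frac{FTX}\sigma\,\Xi\Big)^{1/2}\lesssim xF\max_\sigma\Xi^{1/2}.$$
Here $\mathcal L\asymp Q_2^4Q_3^3$, so
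$$\Xi\lesssim\frac{NQ_1Q_3}x+\frac{Q_2^2Q_3}M+\frac{Q_2^2Q_3}N+\Big(\frac{Q_2^8Q_3^6}x\Big)^{1/4}.$$
By (II), $Q_2^2Q_3\ll x^{1/4}$ and $M\ge N\ge Q/R\gtrsim x^{1/3}$. Each term again saves a fixed power of $x$. This proves (7). $\square$

## 6. The structure of factorable weights

Let $K=\lfloor(\log\log x)^2\rfloor$, and let $\Omega(n)$ count prime factors with multiplicity. Call a finite list of positive numbers $a_i$ a *$(k,\theta)$-pattern* if
$$\sum_{j:\,a_j\ge a_i}a_j+(k-1)a_i\le\theta\qquad\text{for every }i.\tag{9}$$

**Lemma 7.** *Let $k\in\{2,3\}$ and $\theta\le1$, and let $\lambda$ be $k$-fold well factorable of level $Q\le x^\theta$. Then $\lambda\cdot1_{\Omega\le K}$ is a sum of $x^{o(1)}$ functions $c\,g_1*\cdots*g_h$ with the following properties.*

* *We have $h\le K$, $|c|\le x^{o(1)}$ and $|g_i|\le1$.*
* *Each $g_i$ is supported on integers $n\in[x^{a_i},2x^{a_i})$ with $\Omega(n)=\Omega_i$, where $\sum\Omega_i\le K$.*
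* *The list $(a_i)$ is a $(k,\theta)$-pattern.*

*Proof.* We may assume $\lambda\ne0$. Finitely supported arithmetic functions, under Dirichlet convolution, form the polynomial ring $\mathbb C[X_p:p\text{ prime}]$. This is a unique factorization domain. Call the largest element of the support the *length*. Lengths multiply under convolution.

Write $\lambda=c_0\,\pi_1*\cdots*\pi_I$, with the $\pi_i$ irreducible of lengths $P_1\ge\dots\ge P_I\ge2$. Then $I\le\log_2x$. We claim that
$$P_1\cdots P_i\cdot P_i^{k-1}\le Q.\tag{10}$$

Take $1\le P<P_i$ with $P^{k-1}\le Q$, and factor $\lambda$ with $Q_1=\dots=Q_{k-1}=P$. None of $\pi_1,\dots,\pi_i$ divides any of the first $k-1$ factors. So their product divides the last factor, and $P_1\cdots P_i\le Q/P^{k-1}$. This is impossible when $P^{k-1}=Q$, so $P_i^{k-1}\le Q$. Letting $P\to P_i$ gives (10).

Next we bound coefficients. Suppose $\Omega(n_1\cdots n_I)\le K$ and all $\pi_i(n_i)\ne0$. Set $X_p=0$ for every $p\nmid n_1\cdots n_I$. This leaves polynomials in at most $K$ variables, of degree at most $d=\log_2x$ in each.

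The Mahler measure $\mathfrak M$ is multiplicative, and is at most the sum of the absolute values of the coefficients. If a polynomial has partial degrees $d_p$, its coefficient of $\prod X_p^{\nu_p}$ is at most $\prod\binom{d_p}{\nu_p}\mathfrak M$ in absolute value [Mah]. Since $|\lambda|\le1$, we conclude that
$$|c_0|\prod_i|\pi_i(n_i)|\le d^K(d+1)^K=x^{o(1)}.\tag{11}$$

Now split each $\pi_i$ according to the value of $\Omega(n)$ and the interval $[2^b,2^{b+1})$ containing $n$. Expand the product, and keep the nonzero terms whose values of $\Omega$ total at most $K$. In each such term, all but at most $K$ factors are supported at $n=1$. So there are $(\log x)^{O(K)}=x^{o(1)}$ terms.

By (11) we can normalize the remaining factors to be $1$-bounded. Their lower endpoints are at most the corresponding $P_i$, so (10) implies (9). $\square$

Given a partition of a pattern into three classes, let $t_1,t_2,t_3$ be the sums of the classes. The next two lemmas use greedy arguments in the style of [I].

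**Lemma 8.** *Let $0<\varepsilon<10^{-3}$, $\theta=5/8-2\varepsilon$ and $\varepsilon\le\nu\le0.35$. Every $(3,\theta)$-pattern with sum at least $1/4$ has a partition with*
$$t_1\le\nu-\varepsilon,\qquad2\nu+t_2+2t_3\le1-\varepsilon,\qquad3(\nu-t_1)+4t_2\le1-\varepsilon.$$

*Proof.* Put $\Delta=\theta-\sum a_i\in[0,3/8]$. Take three bins with capacities
$$\nu-\varepsilon,\qquad\tfrac14-\varepsilon-\tfrac37\Delta,\qquad\tfrac38-\nu+\tfrac37\Delta.$$
These are nonnegative and total $\theta$. Insert the $a_i$ in decreasing order, using bin 1 whenever possible. By (9), the total free space just before $a_i$ is inserted is at least $3a_i$. So some bin has room.

Bin 1 always holds at most $4/7$ of the free space. This is true at the start, and inserting an item in bin 1 does not increase its share. If $a_i$ goes elsewhere, then bin 1 has free space less than $a_i$, while at least $2a_i$ remains in total.

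Thus the final free spaces $\Delta_1,\Delta_2,\Delta_3$ total $\Delta$, and $\Delta_1\le\frac47\Delta$. It follows that
$$2\nu+t_2+2t_3=1-\varepsilon+\tfrac37\Delta-\Delta_2-2\Delta_3\le1-\varepsilon,$$
$$3(\nu-t_1)+4t_2=1-\varepsilon+3\Delta_1-\tfrac{12}7\Delta-4\Delta_2\le1-\varepsilon.\qquad\square$$

**Lemma 9.** *Let $\theta=37/64$ and $5/12\le\nu\le1/2$. Every $(2,\theta)$-pattern has a partition with*
$$t_1\le\nu,\qquad t_1+t_3\le1-\nu,\qquad8t_2+6t_3\le1.$$

*Proof.* Add a mass $\theta-\sum a_i$ of *filler*, which may be divided arbitrarily. Deleting it at the end preserves all three inequalities.

By (9), each $a_i$ is at most the total mass of the filler and the strictly smaller items. For $0\le z\le\theta$, let $\mathcal C_z$ consist of the filler and the items of size at most $z$. By induction on the items in increasing order, $\mathcal C_z$ has a subcollection of every mass between $0$ and its total. Its total is at least $z$, as one sees by considering the smallest item exceeding $z$, if there is one.

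Put $u=\theta-\nu\in[5/64,31/192]$ and $z=5/32-u$. Since the total mass is now $\theta$, we need
$$t_2+t_3\ge u,\qquad t_2\ge z,\qquad8t_2+6t_3\le1.$$
Choose a subcollection $\mathcal J$ of mass $u$. If $u\le1/8$, take $\mathcal J$ as class 2 and leave class 3 empty. If $z\le0$, take $\mathcal J$ as class 3 and leave class 2 empty; this works since $u<1/6$.

Otherwise $z>0$ and $6u+8z=5/4-2u<1$. There are two cases.

* If $\mathcal J\cap\mathcal C_z$ has mass at least $z$, take a part of it with mass in $[z,2z]$ as class 2. Take the rest of $\mathcal J$ as class 3. Then $8t_2+6t_3\le6u+4z$.
* If not, take $\mathcal J\setminus\mathcal C_z$ as class 3, so that $u-z<t_3\le u$. Take a part of $\mathcal C_z$ of mass exactly $z$ as class 2. Then $8t_2+6t_3\le6u+8z$. $\square$

## 7. Proofs of the theorems

Write
$$\Delta(f;q)=\sum_{n\equiv a\ (q)}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).$$
A sequence $\beta$ supported on $n\sim N$ is *Siegel–Walfisz* if the following holds for every $B$. After restriction to any interval and to $(n,k)=1$, its discrepancy in any reduced residue class is $O_B(\tau(k)^{O(1)}N(\log N)^{-B})$. As in [M], we work with *rough* integers, meaning those with no prime factor below $x^{1/(\log\log x)^3}$.

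**Proposition 10.** *Let $\varepsilon>0$ be small, and let $\eta$ be small in terms of $\varepsilon$. Let $MN\asymp x$. Let $\alpha,\beta$ be divisor-bounded and supported on $m\sim M$, $n\sim N$, with $\beta$ Siegel–Walfisz. Then*
$$\sum_{(q,a)=1}\lambda_q\,\Delta(\alpha*\beta;q)\ll x(\log x)^{-B}$$
*for every $B$, in each of the following cases.*

* *(a) $\lambda$ is triply well factorable of level $Q\le x^{5/8-2\varepsilon}$, $x^\varepsilon\le N\le x^{0.35}$, and $0<|a|\le x^{1+\eta}$. The bound is uniform in $a$.*
* *(b) $\lambda$ is well factorable of level $Q\le x^{37/64-\varepsilon}$, $x^{0.32}\le N\le M$, $a\ne0$ is fixed, and $\beta$ is supported on rough integers.*

*Proof.* First consider (b) with $N\le x^{5/12}$. We use [BFI, Theorem 1] in the form [M, Proposition 8.2], with trivial third factor. It extends to divisor-bounded $\alpha,\beta$ as in the proof of [M, Proposition 5.1]. It gives the required bound for $\lambda=\gamma_1*\gamma_2$, with $1$-bounded factors of lengths $Q_1,Q_2$, provided that each of
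$$Q_1<N,\qquad N^2Q_2<x,\qquad N^2Q_1Q_2^4<x^2,\qquad NQ_1Q_2^5<x^2$$
holds with a fixed power of $x$ to spare.

Take $Q_1=\min(Q,Nx^{-\varepsilon})$ and $Q_2=Q/Q_1\le x^{37/64}/N$. The last three left sides have exponents at most
$$\tfrac{37}{64}+\tfrac5{12}=\tfrac{191}{192},\qquad\tfrac{37}{16}-0.32=1.9925,\qquad\tfrac{185}{64}-0.96<1.94.$$
So this range is settled.

In the remaining cases, we first discard the moduli with $\Omega(q)>K$. By Shiu's theorem [S], they contribute
$$\ll x(\log x)^{O(1)}\sum_{q\le x}\frac{(3/2)^{\Omega(q)-K}}{\varphi(q)}\ll x(\log x)^{-B}.$$

Next we replace $\Delta(\alpha*\beta;q)$ by $\sum_{m,n}\alpha_m\beta_n\mathfrak u(mn;q)$. Since $|\lambda|\le1$, the total difference is at most
$$\sum_{k\le x}\frac1{\varphi(k)}\sum_{1<w\le Z}\frac1{\varphi(w)}\sum_{\chi\bmod w}^{*}\Big|\sum_{(m,k)=1}\alpha_m\chi(m)\Big|\,\Big|\sum_{(n,k)=1}\beta_n\chi(n)\Big|.$$
The large sieve bounds the terms with $w>(\log x)^{B'}$ by $x(\log x)^{O(1)-B'}$. The Siegel–Walfisz condition handles the others. Both reductions are uniform in $a$.

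Now apply Lemma 7. For each term, partition its pattern and convolve the $g_i$ within each class. This gives three sequences bounded by $K^K=x^{o(1)}$ and supported on $[x^{t_i},2^Kx^{t_i}]$. Restrict them to integers coprime to $a$, and split them dyadically. Put $\nu=\min(1/2,\log N/\log x)$.

In case (a), a pattern with sum below $1/4$ gives condition (0) of Proposition 6. For the other patterns, Lemma 8 gives condition (I).

In case (b), the numbers $a_i/(1-\varepsilon)$ form a $(2,37/64)$-pattern. Applying Lemma 9 to it gives condition (II).

In both cases the conditions hold with $\varepsilon/3$ in place of $\varepsilon$. The total is therefore $\ll x^{1+o(1)}Z^{-1/9}$. $\square$

**Passage to the primes.** We use the standard reduction of [M, §5], which is uniform in $a$; see [L2, §§3–4].

Discard the integers below $x(\log x)^{-B-2}$ trivially, split the rest dyadically, and apply partial summation. After renaming $x$ and decreasing $\varepsilon$, it suffices to treat $\Lambda(n)$ on the rough integers of an interval $\mathcal I\subseteq[x,2x]$. With $\delta=\eta/2$, the residue in Theorem 1 still satisfies $|a|\le x^{1+\eta}$.

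Heath-Brown's identity of order 3 expresses this function through $(\log x)^{O(1)}$ convolutions of at most six sequences. Their variables $n_i\sim N_i$ are rough, with $\prod n_i\in\mathcal I$. Each coefficient is $1$, $\log$ or $\mu$, and the variables carrying $\mu$ are $O(x^{1/3})$. Every subconvolution whose length is at least a fixed power of $x$ is Siegel–Walfisz.

When we group the variables into $m$ and $n$, we remove the condition $mn\in\mathcal I$ by cutting both into intervals of relative length $(\log x)^{-B'}$. Shiu's theorem bounds the boundary terms.

*Proof of Theorem 1.* If some $N_i$ lies in $[x^\varepsilon,x^{0.34}]$, apply Proposition 10(a).

Otherwise one or two of the $N_i$ exceed $x^{0.34}$, and these carry the coefficient $1$ or $\log$. The remaining variables have product $M_0\ll x^{5\varepsilon}$.

If there is one large variable, sum over it by the fundamental lemma of the sieve [M, Lemma 5.4]. If there are two, use the divisor function estimate [M, Proposition 5.2], stated uniformly in $a$ in [L2, Proposition 3.2]. It bounds these sums, with absolute values, for moduli up to $(x/M_0)^{2/3-3\varepsilon}$. This exceeds $x^{5/8}$ for small $\varepsilon$. $\square$

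*Proof of Theorem 2.* Suppose some subproduct of the $N_i$ lies in $[x^{0.33},x^{0.67}]$. Let $N$ be the smaller of it and the complementary product, and apply Proposition 10(b).

Otherwise some $N_i$ exceeds $x^{0.67}$. Indeed, if all were below $x^{0.33}$, a partial product would lie in $[x^{0.33},x^{0.66}]$. The large variable carries $1$ or $\log$, and its length exceeds $Q$ by a power of $x$. So the fundamental lemma applies. $\square$
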